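# Sign-changing and asymmetric solitary waves of nonlocal semilinear equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the solitary waves of $|D|^\alpha u+u=F(u)$ on the real line, $0<\alpha<2$, with no assumption on their sign or symmetry. For KdV-type equations and for the Benjamin–Ono equation, every solitary wave is a single symmetric hump. We prove that this classification fails for the fractional KdV and Schrödinger equations with a pure power. Sign-changing solitary waves exist for every $\alpha<1$ when the power is nearly critical, and for all admissible powers when $\alpha$ is small. Near the critical exponent their number is arbitrarily large, and some have no symmetry. For $\alpha$ close to $2$, the ground state is the only solitary wave of the pure power equation, whereas the fractional Gardner equation has infinitely many.

## 1. Introduction

This paper is concerned with the classification of the solitary waves of
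$$Pu=F(u),\qquad P=|D|^\alpha+1,\qquad 0<\alpha<2,\qquad x\in\mathbb R,\tag{1.1}$$
where $|D|^\alpha$ is the Fourier multiplier with symbol $|\xi|^\alpha$. By a *solitary wave* we mean a nonzero real solution in $H^{\alpha/2}(\mathbb R)$. It gives a travelling wave $u(x-t)$ of $v_t-|D|^\alpha v_x+F(v)_x=0$. The model case, which also describes standing waves of the fractional Schrödinger equation, is
$$|D|^\alpha u+u=f(u):=|u|^{p-1}u,\qquad p>1.\tag{1.2}$$
We set
$$q=p+1,\qquad q'=\frac qp,\qquad \delta=\frac{p-1}{p+1},\qquad \beta=1-\delta=\frac2q .$$
The admissible (energy-subcritical) range for (1.2) is $\alpha>\delta$.

The behaviour at infinity of such waves is well understood. Bona and Li [BL] proved exponential decay for analytic symbols. Cappiello, Gramchev and Rodino [CGR] showed that a singularity of the symbol at the origin produces algebraic decay, and pointwise estimates followed in [CN]. These results apply to all decaying solutions, but they do not say which solutions exist.

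For $\alpha=2$ the phase plane gives the answer: each solitary wave is a single symmetric hump. Amick and Toland [AT] proved the same for the Benjamin–Ono equation, where $\alpha=1$ and $F(u)=u^2$. Frank and Lenzmann [FL] proved that (1.2) has a unique ground state. Uniqueness among all positive solutions was obtained by Fall and Weth [FW] for $p=2$, and by Jiang, Zeng and Zhou [JZZ] for a range of powers. Cabré [C] asks whether the classification of bounded solutions of second-order ODEs (monotone, single hump, periodic) persists for the fractional Laplacian.

The usual sources of further solutions are absent here. In higher dimensions, excited states come from the compact embedding of radial functions [BeL], which fails on the line. For fourth-order equations they come from oscillating tails [BCT], whereas the kernel of $P^{-1}$ is positive and monotone. To our knowledge, no sign-changing solitary wave of (1.2) was known for any $\alpha<2$.

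Our main result is the following.

**Theorem 1.1.** *Let $p>1$ and $k\ge2$. There is $\varepsilon_0>0$ such that, for $\delta<\alpha<\delta+\varepsilon_0$, equation (1.2) has:*

*(i) $k-1$ distinct even solitary waves $u_2,\dots,u_k$, where $u_j$ changes sign at least $2j-2$ times;*

*(ii) a sign-changing solitary wave $u_*$ such that $|u_*|$ is not symmetric about any point.*

*As $\alpha\downarrow\delta$ we have $\int|u_j|^q\to jA$ and $\int|u_*|^q\to5A$, where $A=A(p)>0$.*

The first excited state can be obtained uniformly in $p$.

**Theorem 1.2.** *For every $\bar\alpha<1$ there is $\varepsilon_1>0$ such that (1.2) has an even sign-changing solitary wave whenever $\delta<\alpha\le\bar\alpha$ and $\alpha-\delta<\varepsilon_1$. In particular, such a wave exists for each $\alpha<1$ and all $p$ slightly below $\frac{1+\alpha}{1-\alpha}$. If $\alpha$ is below an absolute constant, it exists for every admissible $p$.*

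At the other end of the range, the answer depends on the nonlinearity.

**Theorem 1.3.** *(i) Let $p>1$. If $\alpha<2$ is close enough to $2$, every solitary wave of (1.2) is, up to sign and translation, the ground state.*

*(ii) Let $F(u)=u^3+\gamma u^2$ with $\gamma\ge13$. If $\alpha<2$ is close enough to $2$, then for every $N\ge1$ equation (1.1) has a solitary wave with $2N+1$ humps of alternating sign. In particular, it has infinitely many solitary waves with the same speed.*

The equation in (ii) belongs to the class studied in [CGR]. The mechanism behind Theorems 1.1(ii) and 1.3 is the algebraic tail. Distant humps interact like point charges, with like signs attracting, and a power law allows a second neighbour to balance the first. This requires unequal masses. They are available for the Gardner equation, and near the critical exponent, where the width of a hump is almost free.

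We use the finite-dimensional reduction of Bahri, Li and Rey [BLR]. The waves $u_j$ are analogues of the sign-changing bubble towers of [PW, MP]; fractional towers for other equations appear in [CI, ADQ]. Theorem 1.2 combines the nodal Nehari method [BWW] with a compactness threshold due to symmetry, as in [ClS]. Lemma 3.1 is a form of the Hamiltonian identity of [CS]. The fourth step of Section 4 is inspired by moving planes in integral form [CLO], and the use of the shortest gap in Section 6 recalls [GK].

Our results do not decide the intermediate range, which includes the modified Benjamin–Ono equation $\alpha=1$, $p=3$. Nor do they show that (1.2) has infinitely many solitary waves for fixed $\alpha$ and $p$.

## 2. Examples

**The modified fractional KdV equation.** For $|D|^\alpha u+u=u^3$ the admissible range is $\alpha>1/2$. Up to symmetries, the number of solitary waves is one for $\alpha$ near $2$, and it tends to infinity as $\alpha\downarrow1/2$.

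**The Gardner equation.** The equation $-u''+u=u^3+\gamma u^2$ has exactly two solitary waves up to translation, namely
$$Q_\pm(x)=\Big(\tfrac\gamma3\pm\sqrt{\tfrac{\gamma^2}9+\tfrac12}\,\cosh x\Big)^{-1}.$$
With $\varphi=\arctan\frac{3}{\sqrt2\gamma}$, their masses are $m_+=\int Q_+=2\sqrt2\,\varphi$ and $m_-=\int Q_-=-2\sqrt2\,(\pi-\varphi)$. Hence
$$m_+<|m_-|/17\qquad\text{for }\gamma\ge13.\tag{2.1}$$

**Three charges.** The wave $u_*$ is governed by the following model. Let $h,\kappa,r>0$. Let $\Phi>0$ be smooth and log-convex on $(0,\infty)$, with $\Phi'<0$, $\Phi(0+)=\infty$, $\Phi(\infty)=0$ and $|\Phi'(2x)|\ge c|\Phi'(x)|$. For positive $\Lambda_1,\Lambda_2,\Lambda_3,\ell_1,\ell_3$, put $\ell=\ell_1+\ell_3$ and
$$I_{12}=\Lambda_1\Lambda_2\Phi(\ell_1),\qquad I_{23}=\Lambda_2\Lambda_3\Phi(\ell_3),\qquad I_{13}=\Lambda_1\Lambda_3\Phi(\ell),$$
$$\Psi=\sum_{i=1}^3\Big(\frac hr\Lambda_i^r-\kappa n_i\log\Lambda_i\Big)+I_{12}+I_{23}-I_{13},\qquad (n_1,n_2,n_3)=(2,2,1).$$

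**Proposition 2.1.** *The critical set of $\Psi$ is compact in $(0,\infty)^5$, and $\nabla\Psi$ has nonzero degree on its relatively compact neighbourhoods.*

*Proof.* Replace $\Phi$ by $(1-t)\Phi+t/x$ with $0\le t\le1$. The hypotheses hold uniformly in $t$. At a critical point,
$$h\Lambda_1^r=2\kappa+I_{13}-I_{12},\qquad h\Lambda_2^r=2\kappa-I_{12}-I_{23},\qquad h\Lambda_3^r=\kappa+I_{13}-I_{23},$$
$$\Lambda_2\Phi'(\ell_1)=\Lambda_3\Phi'(\ell),\qquad \Lambda_2\Phi'(\ell_3)=\Lambda_1\Phi'(\ell).$$
The second equation bounds $\Lambda_2$, $I_{12}$ and $I_{23}$. Since $|\Phi'|/\Phi$ is nonincreasing, the last two give $I_{13}\ge\max(I_{12},I_{23})$. Thus $\Lambda_1,\Lambda_3\ge c$.

Suppose $\ell_1\ge\ell_3$; the other case is treated in the same way. The doubling condition gives $\Lambda_3\le C\Lambda_2$, hence $\Lambda_2\ge c$ and $I_{13}\le CI_{12}\le C$. So all the $\Lambda_i$ lie in a compact set, and $\ell_1,\ell_3\ge c$. If $\ell\to\infty$, the last two equations force $\ell_1,\ell_3\to\infty$. Then all $I_{ij}\to0$ and $\Lambda_2/\Lambda_3\to2^{1/r}$, while the fourth equation gives $\Lambda_2\le\Lambda_3$. This contradiction proves compactness, uniformly in $t$.

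It remains to treat $\Phi=1/x$. In the coordinates $s_i=\log\Lambda_i$, $\tau=\ell_1/\ell$ and $\lambda=I_{13}$, we have
$$\Psi=\psi(s)+\lambda\big(\Theta(s,\tau)-1\big),\qquad \Theta=\frac{e^{s_2-s_3}}{\tau}+\frac{e^{s_2-s_1}}{1-\tau}.$$
Here $\psi$ is coercive with positive definite Hessian, $\Theta$ is convex, and $\Theta_{\tau\tau}>0$. The free minimum of $\psi$ has $s_2>s_3$, so it violates $\Theta\le1$. Therefore $\Psi$ has exactly one critical point: the minimizer of $\psi$ on $\{\Theta\le1\}$, with its Lagrange multiplier $\lambda>0$. The Hessian there is a positive definite matrix bordered by $\nabla\Theta\neq0$, so it is invertible. ∎

## 3. Kernel identities and estimates

Let $G=G_\alpha$ be the kernel of $P^{-1}$, and let $K=-G'$ on $(0,\infty)$. Rotating the contour in the Fourier integral gives
$$G(x)=\int_0^\infty e^{-\lambda|x|}w(\lambda)\,d\lambda,\qquad w(\lambda)=\frac1\pi\,\frac{\lambda^\alpha\sin\frac{\pi\alpha}2}{1+2\lambda^\alpha\cos\frac{\pi\alpha}2+\lambda^{2\alpha}}.\tag{3.1}$$
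Thus $\int G=1$, and $G$ is positive, decreasing and log-convex on $(0,\infty)$. Since $w(\lambda/2)\ge cw(\lambda)$, we also have $K(2x)\ge cK(x)$. For $\alpha<1$ we have $G\le G^0_\alpha$, where $G_\alpha^0=\mathrm{const}\cdot|x|^{\alpha-1}$ is the kernel of $|D|^{-\alpha}$.

If $u\in H^{\alpha/2}$ and $Pu-f(u)\in C_c^\infty$, the usual subcritical bootstrap gives $u\in H^{1+\alpha}$, as in [FL].

**Lemma 3.1.** *Let $g\in H^1$ and $u=G*g$. For every bounded Lipschitz function $X$,*
$$\int Xu'g=\frac12\iint\big(X(x)-X(y)\big)G'(x-y)g(x)g(y)\,dx\,dy.\tag{3.2}$$
*If $\alpha>1$, then for every $z\in\mathbb R$,*
$$\int_{-\infty}^zu'g=\iint_{x<z<y}K(y-x)g(x)g(y)\,dx\,dy.\tag{3.3}$$

*Proof.* If $G'\in L^1$, which holds for $\alpha>1$, write $u'=G'*g$ and use that $G'$ is odd. This gives (3.2) for any bounded $X$, hence also (3.3). In general, restrict (3.1) to $\lambda<n$ and let $n\to\infty$, using $xG'\in L^1$. ∎

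In the rest of this section and in Section 4, $p$ is fixed and $\varepsilon=\alpha-\delta\downarrow0$. We write $\|u\|^2=\int uPu$. Since $|\xi|^\alpha+1\ge|\xi|^\delta$, we have $\|u\|_q\le C\|u\|$ uniformly in $\varepsilon$.

Let $U=U(0)(1+x^2)^{-\beta/2}$ be the positive solution of $|D|^\delta U=U^p$, see [L]. Put $\rho=U^p$, $m=\int\rho$ and $A=\int U^q$. A *bubble* with centre $x_i$ and scale $\mu_i$ is
$$U_i(x)=\mu_i^{-\beta/2}U\Big(\frac{x-x_i}{\mu_i}\Big),\qquad\text{and we set}\qquad\rho_i=U_i^p,\quad W_i=G*\rho_i .$$
A dot denotes $\frac2\beta\mu_i\partial_{\mu_i}$. Thus
$$\dot U=\frac{x^2-1}{x^2+1}\,U,\qquad|\dot\rho_i|\le p\rho_i,\qquad\int\dot\rho_i=\int\rho_i=m\mu_i^{\beta/2},\qquad\int\dot\rho_iU_i=0.$$
We shall use that the kernel of $|D|^\delta-pU^{p-1}$ in $\dot H^{\delta/2}$ is spanned by $\dot U$ and $U'$, see [CFW].

Define a small number $\mu_*$ by
$$\mu_*^\delta=\varepsilon\ \ (\delta<\tfrac12),\qquad \mu_*^{1/2}\log\tfrac1{\mu_*}=\varepsilon\ \ (\delta=\tfrac12),\qquad \mu_*^\beta=\varepsilon\ \ (\delta>\tfrac12),$$
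and let $d=\mu_*\varepsilon^{-1/\beta}$. If $\delta\le\frac12$, then $d\to0$ and we put $\Phi=m^2G^0_\delta$. If $\delta>\frac12$, then $d=1$ and we put $\Phi=m^2G_\delta$. In both cases $\Phi$ satisfies the hypotheses of Proposition 2.1.

A *configuration* is a finite family of bubbles, with signs $\sigma_i=\pm1$, of two kinds.

- A *base bubble* has $\mu_i=\mu_*\Lambda_i^{2/\beta}$ and $x_i=dy_i$.
- Any bubble $j$ may carry one *child* $i$, with $\sigma_i=-\sigma_j$, $\mu_i=\mu_j(\varepsilon\vartheta_i)^{2/\beta}$ and $x_i=x_j+\mu_j\zeta_i$.

The parameters $\Lambda_i$, $\vartheta_i$ and $|y_i-y_j|$ range over compact subsets of $(0,\infty)$, the $y_i$ are bounded, and $|\zeta_i|\le1$. All estimates are uniform in these parameters.

Note that $\mu_i^\varepsilon\to1$ and $\mu_i^\beta\le C\varepsilon$. From (3.1), the bound $G\le\min(G_\alpha^0,1/|x|)$ and convexity, we obtain
$$G(x)+|xG'(x)|\le C|x|^{-\beta},\qquad \mu_i^\beta G(\mu_ix)\to G^0_\delta(x),\qquad m^2d^\beta G(dx)\to\Phi(x),\tag{3.4}$$
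with convergence in $C^1_{\rm loc}(\mathbb R\setminus0)$. In particular $W_i+|\dot W_i|\le CU_i$.

Let $\Omega_i=\{U_i=\max_jU_j\}$. Given $\phi$ with $\|\phi\|_q=o(\sqrt\varepsilon)$, set
$$R_i=\sum_{j\ne i}U_j+\sum_j|W_j-U_j|+|\phi|.$$

**Lemma 3.2.** *(a) For $0<s<q$ and $j\ne i$,*
$$\int_{\Omega_i}R_i^q=O(\varepsilon^{q/2}),\qquad\int_{\Omega_i}U_i^{q-s}R_i^s=o(\varepsilon^{s/2}),\qquad\int_{\Omega_i}U_i\rho_j=o(\varepsilon),\qquad\int U_i\rho_j=O(\varepsilon).$$
*Moreover $\|\dot W_i-\dot U_i\|_q=O(\sqrt\varepsilon)$.*

*(b) There are $\kappa,h,r>0$ such that $\varepsilon^{-1}\int\rho_i\dot W_i$ equals $\kappa-h\Lambda_i^r+o(1)$ for a base bubble, and $\kappa+o(1)$ for any other bubble.*

*(c) For $j\neq i$, up to $o(1)$,*
$$\varepsilon^{-1}\!\int\rho_j\dot W_i=\begin{cases}\Lambda_i\Lambda_j\Phi(|y_i-y_j|)&\text{if both are base bubbles},\\ m\vartheta_iU(\zeta_i)&\text{if $i$ is the child of $j$},\\ m\vartheta_j\dot U(\zeta_j)&\text{if $j$ is the child of $i$},\\0&\text{otherwise.}\end{cases}$$

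*Proof.* We begin with (b). Let $H_i=(G^0_\alpha-G)*\rho_i$ and
$$B_i=\int\rho_iH_i=\frac{\mu_i^\beta}{2\pi}\int\frac{\hat\rho(\mu_i\xi)^2}{|\xi|^\alpha(1+|\xi|^\alpha)}\,d\xi .$$
By scaling, $\int\rho_iW_i=\mu_i^\varepsilon A_\varepsilon-B_i$, where $A_\varepsilon\to A$. Hence
$$\int\rho_i\dot W_i=\Big(\frac A\beta+o(1)\Big)\varepsilon-\frac12\dot B_i.$$
The transforms of $\rho$ and $\dot\rho$ are continuous, rapidly decreasing and equal to $m$ at $0$. So $B_i$ and $\dot B_i$ are asymptotic to positive multiples of $\mu_i^\delta$, $\mu_i^{1/2}\log(1/\mu_i)$ or $\mu_i^\beta$, in the three cases defining $\mu_*$. This proves (b), with $r=\min(2,2\delta/\beta)$. It also shows that $B_i=O(\varepsilon)$.

Next we write $W_j-U_j=(|D|^{-\alpha}-|D|^{-\delta})\rho_j-H_j$. The first term is $O(\varepsilon|\log\varepsilon|)$ in $\dot H^{\delta/2}$. Split $H_j$ at frequency $L\ge1$. The low-frequency part is at most $C_L\mu_j^{\beta/2}\le C_L\sqrt\varepsilon$, both in $L^\infty$ and in $\dot H^{\delta/2}$. The squared $\dot H^{\delta/2}$ norm of the high-frequency part is at most $L^{-\delta}B_j$.

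Therefore the $L^q$ norm of $W_j-U_j$ is $O(\sqrt\varepsilon)$ on $\mathbb R$, and $o(\sqrt\varepsilon)$ on intervals whose length tends to zero. Hölder's inequality inside and outside $|x-x_i|<L\mu_i$, with $L$ large, gives the bounds in (a) for the terms $W_j-U_j$ and $\phi$. The bound on $\dot W_i-\dot U_i$ follows in the same way, since $|\dot H_i|\le pH_i$.

For the interactions, note that $U_i^q\,dx$ is a multiple of the harmonic measure of the upper half-plane at the point $(x_i,\mu_i)$. The hyperbolic distance $T$ between two such points satisfies
$$2\cosh T=\frac{\mu_i^2+\mu_j^2+(x_i-x_j)^2}{\mu_i\mu_j}.$$
Hence $e^{-\beta T/2}=O(\varepsilon)$, and it is $O(\varepsilon^2)$ in the last case of (c). A Möbius map makes the two bubbles concentric and preserves integrals that are homogeneous of degree $q$. With $v(t)=(2\cosh t)^{-\beta/2}$, we obtain for $0<s\le q$
$$\int_{U_i\ge U_j}U_i^{q-s}U_j^s=2U(0)^q\int_{-\infty}^{T/2}v(t)^{q-s}v(t-T)^s\,dt=O\big(\varepsilon^{\min(s,q/2)}\big),$$
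with an extra factor $|\log\varepsilon|$ only when $s=q/2$. In the same coordinates, dominated convergence gives $\int\rho_iU_j\sim mU(0)e^{-\beta T/2}$. This completes (a).

For (c) we may label the pair so that $\mu_i\le C\mu_j$. The last asymptotics then reads $\int\rho_iU_j\sim m\mu_i^{\beta/2}U_j(x_i)$. Also $U_j/U_j(x_i)\to1$ on $|x-x_i|\le L\mu_i$. So the complement of this interval contributes a fraction of the integral that is arbitrarily small for large $L$. By domination, that region is also negligible in $\int\dot\rho_iW_j=\int\rho_j\dot W_i$ and in $\int\rho_i\dot W_j$. On the interval itself we use the following locally uniform consequences of (3.4):
$$\mu_j^{\beta/2}W_j(x_j+\mu_jy)\to U(y),\qquad m\mu_j^{-\beta/2}d^\beta W_j(x_j+dy)\to\Phi(|y|)\quad(y\ne0).$$
For $\dot W_j$ the corresponding limits are $\dot U$ and $\Phi$. This gives (c). ∎

## 4. Proof of the main result

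We divide the proof of Theorem 1.1 into five steps.

**First step: reduction.** Fix an even function $Y\in C_c^\infty$, $Y\ge0$, $Y\not\equiv0$, supported in $2\le|x|\le3$. Let $Z=Y\operatorname{sign}x$. Then $\int Y\dot U>0$ and $\int ZU'<0$. Put $Y_i=\mu_i^{-p\beta/2}Y((x-x_i)/\mu_i)$, and define $Z_i$ likewise.

Set $W=\sum\sigma_iW_i$ and $\rho_*=PW=\sum\sigma_i\rho_i$. We look for $u=W+\phi$ and numbers $a_i,b_i$ such that
$$Pu-f(u)=\sum_i(a_iY_i+b_iZ_i),\qquad\int(u-\sigma_iU_i)Y_i=\int uZ_i=0.\tag{4.1}$$
On $\Omega_i$ we have $|u-\sigma_iU_i|\le R_i$, so $|f(u)-\rho_*|\le C(U_i^{p-1}R_i+R_i^p)$. Lemma 3.2(a) shows that, whenever $\|\phi\|_q=o(\sqrt\varepsilon)$,
$$\|f(u)-\rho_*\|_{q'}=o(\sqrt\varepsilon).\tag{4.2}$$
Hence $(W,0,0)$ solves (4.1), including the constraints, up to an error $o(\sqrt\varepsilon)$.

The linearization of (4.1) at this point is Fredholm of index zero. We claim that its inverse is uniformly bounded. Otherwise there are $(\phi,a,b)$ with $\|\phi\|+|a|+|b|=1$ whose images tend to zero. Along a subsequence, $\mu_i^{\beta/2}\phi(x_i+\mu_i\,\cdot)\rightharpoonup\psi_i$ in $\dot H^{\delta/2}$.

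In this frame the symbol of $P$ becomes $\mu_i^{-\varepsilon}|\xi|^\alpha+\mu_i^\delta$, which tends to $|\xi|^\delta$. Moreover $f'(W)-p\sum U_j^{p-1}\to0$ in $L^{1/\delta}$, and the other bubbles disappear weakly. Testing with functions whose transforms lie in $C_c^\infty(\mathbb R\setminus0)$, we get
$$(|D|^\delta-pU^{p-1})\psi_i=a_iY+b_iZ,\qquad\int\psi_iY=\int\psi_iZ=0,$$
with the limiting values of $a_i,b_i$. Pairing with $\dot U$ and $U'$ gives $a_i=b_i=0$, and nondegeneracy then gives $\psi_i=0$. Thus $\int f'(W)\phi^2\to0$ and $\|\phi\|\to0$, a contradiction.

The map $f':L^q\to L^{1/\delta}$ is uniformly continuous on bounded sets. The contraction principle therefore gives a solution of (4.1) with
$$\|\phi\|+|a|+|b|=o(\sqrt\varepsilon).$$
It is unique in a fixed small ball and continuous in the parameters. It remains to choose the parameters so that $a=b=0$.

**Second step: the scales.** Test (4.1) with $\dot W_i$. We have $\int Z_i\dot W_i=0$ and $\int Y_i\dot W_i\to\int Y\dot U$. For $j\ne i$ we have $\int Y_j|\dot W_i|=O(\varepsilon)$. Hence
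$$a_i\Big(\int Y\dot U+o(1)\Big)=\int u\dot\rho_i-\int(f(u)-\rho_*)\dot W_i-\int\rho_*\dot W_i+o(\varepsilon).$$
By (4.2) and Lemma 3.2(a), the middle integral equals $\int_{\Omega_i}(f(u)-\rho_*)\dot U_i+o(\varepsilon)$. On $\Omega_i$, Taylor's formula gives
$$\big|(f(u)-\rho_*)\dot U_i-\dot\rho_i(u-\sigma_iU_i)\big|\le C\Big(U_i^{p-1}R_i^2+R_i^q+\sum_{j\ne i}U_i\rho_j\Big).$$
On $\Omega_j$ with $j\neq i$, we have $|\dot\rho_i(u-\sigma_iU_i)|\le C(U_j\rho_i+R_j^q)$. All these bounds integrate to $o(\varepsilon)$. Since $\int\dot\rho_iU_i=0$, the first two integrals cancel up to $o(\varepsilon)$. Therefore
$$\mathcal A_i:=\frac{\sigma_ia_i}{\varepsilon}\int Y\dot U=-\frac1\varepsilon\sum_j\sigma_i\sigma_j\int\rho_j\dot W_i+o(1),\tag{4.3}$$
and the limit is given by Lemma 3.2(b) and (c).

We can now prove (i). Take one base bubble at the origin and a chain of descendants $2,\dots,j$, with all $\zeta_i=0$. By uniqueness, $u$ is even and $b=0$. With $m_0=mU(0)$ and $\vartheta_{j+1}=0$, formula (4.3) gives
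$$\mathcal A_1\to h\Lambda_1^r-\kappa-m_0\vartheta_2,\qquad\mathcal A_i\to m_0(\vartheta_i-\vartheta_{i+1})-\kappa\quad(2\le i\le j).$$
The limit is an invertible affine function of $(\Lambda_1^r,\vartheta_2,\dots,\vartheta_j)$. It vanishes at $h\Lambda_1^r=j\kappa$, $m_0\vartheta_i=(j+1-i)\kappa$. By degree theory, $a=0$ at some nearby parameter value when $\varepsilon$ is small.

The constraint in (4.1) shows that $u$ takes the sign $\sigma_i$ somewhere in $2\mu_i\le|x|\le3\mu_i$. So $u$ changes sign at least $2j-2$ times. Finally, $\|u-\sum\sigma_iU_i\|_q\to0$ gives $\int|u|^q\to jA$.

**Third step: the forces between groups.** For (ii), take base bubbles $1,2,3$ with signs $+,-,+$ and positions $(y_1,y_2,y_3)=(-\ell_1,0,\ell_3)$. Let bubbles $1$ and $2$ carry children $4$ and $5$.

Fix $c>0$ with $3c<\min(\ell_1,\ell_3)$ for all the parameters considered. Take a smooth $\chi$ equal to $1$ on $(-\infty,-2c]$ and to $0$ on $[-c,\infty)$. Set $X_1(x)=d\,\chi(x/d)$, $X_3(x)=X_1(-x)$ and
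$$\mathcal B_i=\varepsilon^{-1}\int X_iu'\,(Pu-f(u)),\qquad i=1,3.$$
We claim that
$$\mathcal B_1=\partial_{\ell_1}\Psi+o(1),\qquad\mathcal B_3=-\partial_{\ell_3}\Psi+o(1).\tag{4.4}$$

Write $X=X_1$. The support of $X'$ is at distance comparable to $d$ from all the centres, and $(\mu_*/d)^\beta=\varepsilon$. Hence
$$\int Xu'f(u)=-\frac1q\int X'|u|^q=O(\varepsilon^{q/2})=o(\varepsilon).$$
By (3.2), $\int Xu'Pu=\frac12\int Pu\,\mathcal C(Pu)$, where $\mathcal C$ has the symmetric kernel $(X(x)-X(y))G'(x-y)$. By (3.4) and the Hardy–Littlewood–Sobolev (HLS) inequality, $\mathcal C:L^{q'}\to L^q$ is uniformly bounded.

Let $\rho^0=\sum\sigma_i\rho_i\mathbf 1_{|x-x_i|<cd/2}$. By (4.1) and (4.2), $\|Pu-\rho^0\|_{q'}=o(\sqrt\varepsilon)$. Since $X$ is constant on each interval $|x-x_i|\le3cd/4$,
$$|\mathcal C\rho^0|\le C\sum_i\mu_i^{\beta/2}|x-x_i|^{-\beta}\mathbf 1_{|x-x_i|>3cd/4},\qquad\text{so}\qquad\|\mathcal C\rho^0\|_q=O(\sqrt\varepsilon).$$
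We may therefore replace $Pu$ by $\rho^0$, with an error $o(\varepsilon)$. In the resulting integral, pairs within one group contribute zero, and the masses of the children are negligible. By (3.4),
$$\frac1{2\varepsilon}\int\rho^0\,\mathcal C\rho^0=\Lambda_1\Lambda_2\Phi'(\ell_1)-\Lambda_1\Lambda_3\Phi'(\ell_1+\ell_3)+o(1).$$
This proves (4.4) for $\mathcal B_1$. The proof for $\mathcal B_3$ is the same.

**Fourth step: the position of a child.** The force on a child is too small to be detected by the estimates above. We determine its sign by reflection.

*Claim. Fix $\zeta_0\in(0,1]$, and let $i$ be the child of $j$. If $|\zeta_i|=\zeta_0$ and $\varepsilon$ is small, then $\sigma_jb_i\zeta_i>0$.*

For any bubble $l$, put
$$u^l=\mu_l^{\beta/2}u(x_l+\mu_l\,\cdot),\qquad g^l=\mu_l^{p\beta/2}(Pu)(x_l+\mu_l\,\cdot),\qquad G^l=\mu_l^\beta G(\mu_l\,\cdot).$$
Then $u^l=G^l*g^l$, and $g^l$ is bounded in $L^{q'}$.

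We first show that $u^l\to\sigma_lU$ locally uniformly, away from the centre of its child if it has one. The convergence holds there in $L^q_{\rm loc}$. For a cutoff $\chi$ supported in a short interval of this set,
$$\chi u^l=G^l*(\chi g^l)+[\chi,G^l*]g^l .$$
The kernel of the commutator is at most $C\langle x-y\rangle^{-\beta}$, so the last term is uniformly bounded. The $L^{1/\delta}$ norm of $|u^l|^{p-1}$ on the interval is small. By HLS and absorption, $\chi u^l$ is bounded in $L^s$ for some fixed $s>\max(q,p/\delta)$. The integral equation then gives local equicontinuity, as required.

Now let $\zeta=\zeta_i$ and $\sigma=-\sigma_j\operatorname{sign}\zeta$. Suppose, for a contradiction, that $\sigma b_i\ge0$ along a sequence. For $y>0$ put $v(y)=\sigma\big(u^j(\zeta+y)-u^j(\zeta-y)\big)$. Then
$$v(y)=\int_0^\infty N(y,t)\,\sigma\big(g^j(\zeta+t)-g^j(\zeta-t)\big)dt,\qquad N(y,t)=G^j(y-t)-G^j(y+t)>0.$$

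Fix a small $\eta>0$. We have $g^j\to\sigma_j\rho$ weakly in $L^{q'}$, and uniformly on $\eta\le|t-\zeta|\le2\eta$. Also $\sigma\sigma_j(\rho(\zeta+t)-\rho(\zeta-t))>0$ for all $t>0$. By (3.4), $N\le C|y-t|^{-\beta}$, and $N\le Cy\,t^{-1-\beta}$ for $t\ge2y$. So the contribution of $t>\eta$, divided by $y$, converges uniformly on $(0,\eta]$ to a function with a positive lower bound.

In the region $t<\eta$, the term $a_iY_i$ cancels by evenness and the term $b_iZ_i$ contributes nonnegatively. No other multiplier is present there.

We now pass to the scale of the child and keep the name $v$. On the interval $(0,\eta\mu_j/\mu_i)$ we obtain
$$v>\mathcal T(Vv),\qquad\int vZ=0 .$$
Here $\mathcal T$ has kernel $G^i(y-t)-G^i(y+t)$ on this interval, and $V\ge0$ is the difference quotient of $f$ between $u^i(y)$ and $u^i(-y)$. We have $V\to pU^{p-1}$ locally uniformly. On the whole interval, $\limsup\|V-pU^{p-1}\|_{1/\delta}$ is arbitrarily small if $\eta$ is small.

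Write $v=v_+-v_-$ with $v_\pm\ge0$. If $v_-$ vanished, then $v>0$, contradicting $\int vZ=0$. So we may multiply $v$ by a constant to get $\|v_-\|_q=1$. We have
$$v_-\le\big(\mathcal T(Vv_-)-\mathcal T(Vv_+)\big)_+ .\tag{4.5}$$
For small $\eta$, HLS gives $1\le C\|U^{p-1}v_-\|_{q'}+\frac12$. Since $v_-\geq0$, it follows that $v_-$ has a nonzero weak limit $\omega\ge0$ in $L^q$.

The odd extension of $\mathcal T(Vv_-)$ is bounded in $\dot H^{\delta/2}$. Hence it converges in $L^1_{\rm loc}$ to $\mathcal T_0(pU^{p-1}\omega)$, where $\mathcal T_0$ is the operator built from $G^0_\delta$. Thus $\omega\le\mathcal T_0(pU^{p-1}\omega)$.

On the half-line we have $|U'|=\mathcal T_0(pU^{p-1}|U'|)$. Integrating against $U^{p-1}|U'|$ shows that the last inequality is an equality. In particular $\omega>0$.

If $\int_2^3v_+\ge c$ along a subsequence, then $\mathcal T(Vv_+)\ge c'>0$ on $[2,3]$. By (4.5), $\omega\le(\omega-c')_+$ there, which is impossible. So $\int_2^3v_+\to0$, and
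$$0=\int vZ\to-\int\omega Z<0.$$
This contradiction proves the claim.

**Fifth step: conclusion.** Consider the map
$$\mathcal M=(\mathcal A_1+\mathcal A_4,\ \mathcal A_2+\mathcal A_5,\ \mathcal A_3,\ \mathcal B_1,\ -\mathcal B_3,\ \mathcal A_4,\ \mathcal A_5).$$
By (4.3) and (4.4), it converges uniformly to a continuous map. At $\zeta_4=\zeta_5=0$ the limit is
$$\big(\Lambda_1\partial_{\Lambda_1}\Psi,\ \Lambda_2\partial_{\Lambda_2}\Psi,\ \Lambda_3\partial_{\Lambda_3}\Psi,\ \partial_{\ell_1}\Psi,\ \partial_{\ell_3}\Psi,\ m_0\vartheta_4-\kappa,\ m_0\vartheta_5-\kappa\big).$$
By Proposition 2.1, this has nonzero degree on a relatively compact open set $\mathcal O\subset(0,\infty)^7$.

Fix $\zeta_0$ small, and then take $\varepsilon$ small. By the claim, the linear homotopy joining $(\mathcal M,\sigma_1b_4,\sigma_2b_5)$ to the product of this limit with $(\zeta_4,\zeta_5)$ has no zero on the boundary of $\mathcal O\times(-\zeta_0,\zeta_0)^2$. So for some parameters we have $a=0$, $b_4=b_5=0$ and $\mathcal B_1=\mathcal B_3=0$.

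For $i=1,2,3$ we have $\mu_i\int u'Z_i\to\sigma_i\int U'Z\ne0$. Therefore $\mathcal B_1=\mathcal B_3=0$ gives $b_1=b_3=0$. The identity $\int u'(Pu-f(u))=0$ then gives $b_2=0$. Hence $u_*=u$ solves (1.2), and it changes sign by (4.1).

Along subsequences, the image of the measure $|u_*|^qdx$ under $x\mapsto x/d$ converges, with its total mass, to three atoms. They lie at $-\ell_1,0,\ell_3$ and have weights $2A,2A,A$. No reflection preserves this measure, so $|u_*|$ is not symmetric for small $\varepsilon$. Theorem 1.1 is proved. ∎

## 5. Proof of Theorem 1.2

Here $\varepsilon=\alpha-\delta$, and $p$ is allowed to vary. After a scaling, we may replace the symbol of $P$ by
$$a(\xi)=\tfrac\delta\alpha|\xi|^\alpha+1-\tfrac\delta\alpha .$$
Convexity of the exponential and Taylor's formula give
$$0\le a(\xi)-|\xi|^\delta\le\tfrac12\,\delta\varepsilon\,(\log|\xi|)^2\max(1,|\xi|^\alpha).\tag{5.1}$$
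Let $(\cdot,\cdot)$ and $\|\cdot\|$ be the associated scalar product and norm. Put $S=\inf\|u\|^2/\|u\|_q^2$ and $E=S^{1/\delta}$.

Write $u^+=\max(u,0)$ and $u^-=\min(u,0)$. The product $(u^+,u^-)$ is a positive multiple of $\iint|u^+(x)u^-(y)||x-y|^{-1-\alpha}$. Define
$$\mathcal N=\Big\{u\text{ even}:\ u^\pm\ne0,\ (u,u^\pm)\le\int|u^\pm|^q\Big\},\qquad E_1=\inf_{\mathcal N}\int|u|^q .$$
On $\mathcal N$ we have $\int|u^\pm|^q\ge E$.

**First step: if $E_1<3E$, the infimum is attained.** A minimizing sequence $u_n$ is bounded, so we may assume $u_n\to u$ weakly and almost everywhere. Let $r_n=u_n^+-u^+$. By the Brezis–Lieb lemma, $\limsup\int|r_n|^q\le E_1-E<2E$.

Take a smooth $\chi_+$ equal to $1$ on $[1,\infty)$ such that $\chi_+^2+\chi_-^2=1$, where $\chi_-(x)=\chi_+(-x)$. The localization error $\|\chi_+r_n\|^2+\|\chi_-r_n\|^2-\|r_n\|^2$ is given by a Hilbert–Schmidt kernel, so it tends to zero. Since $r_n$ is even and tends to zero in $L^q_{\rm loc}$, we get
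$$\|r_n\|^2\ge2^\delta S\|r_n\|_q^2-o(1)\ge\int|r_n|^q+c\|r_n\|_q^2-o(1).$$
Fatou's lemma for the cross term now gives
$$(u,u^+)+c\limsup\|r_n\|_q^2\le\int|u^+|^q .$$
If $u^+=0$, this contradicts $\int|u_n^+|^q\ge E$. The same argument applies to $u^-$. So $u\in\mathcal N$, and $u$ is a minimizer.

**Second step: a minimizer is a solution.** Both constraints hold with equality, since otherwise we could shrink $u^+$ or $u^-$. Let $J(u)=\frac12\|u\|^2-\frac1q\int|u|^q$. Using $2st\le s^2+t^2$, we find
$$J(su^++tu^-)<J(u)=\tfrac\delta2E_1\qquad\text{for }s,t>0,\ (s,t)\ne(1,1).$$
Suppose that $J'(u)\varphi<0$ for some even $\varphi$. On a small square centred at $(1,1)$, put $\tilde u=su^++tu^-+\chi(s,t)\varphi$. Here $\chi\ge0$ is small and continuous, positive at the centre and zero on the boundary. Then $J(\tilde u)<J(u)$ throughout the square.

The quantity $J'(\tilde u)\tilde u^+$ is positive on the side where $s$ is smallest and negative on the opposite side. The same holds for $J'(\tilde u)\tilde u^-$ with respect to $t$. Miranda's theorem gives a point where both vanish. At this point $\tilde u\in\mathcal N$ and $J(\tilde u)\ge\frac\delta2E_1$, a contradiction.

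**Third step: $E_1<3E$.** Constants now depend only on $\bar\alpha$, unless indicated. Let $U=(1+x^2)^{-\beta/2}$, and let $\mathcal E$ be the quadratic form of $|D|^\delta$. The kernel of $\mathcal E$ is at most $C\delta|x-y|^{-1-\delta}$.

By Lieb's theorem [L], $U$ minimizes $\mathcal E(u)/\|u\|_q^2$, and the minimum $S_\delta$ is bounded below for $0<\delta\le\bar\alpha$. By (5.1), $S\ge S_\delta$.

Let $v=U\chi$, where $\chi\in C_c^\infty(\mathbb R\setminus0)$ is even and $0\le\chi\le1$. The identity
$$(v(x)-v(y))^2=(U(x)-U(y))\big(U\chi^2(x)-U\chi^2(y)\big)+U(x)U(y)(\chi(x)-\chi(y))^2,$$
Hölder's inequality and the substitution $x=\tan(t/2)$ give
$$\mathcal E(v)\le S_\delta\|v\|_q^2+C\delta\int_{-\pi}^{\pi}\!\int_{-\pi}^{\pi}\frac{(\chi(t)-\chi(t'))^2}{|\sin\frac{t-t'}2|^{1+\bar\alpha}}\,dt\,dt'.$$
Choose $\chi$ to cut off $\eta$-neighbourhoods of $t=0$ and $t=\pi$. Then the double integral is $O(\eta^{1-\bar\alpha})$. So we can fix $\chi$, independently of $\delta$, such that after normalizing $\|v\|_q=1$ we have $\mathcal E(v)\le S_\delta(1+\delta/9)$.

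Let $\tilde v=-R^{-\beta/2}v(\cdot/R)$. It has the same energy $\mathcal E$ and the same $L^q$ norm as $v$. For a large fixed $R$, the supports are disjoint and
$$\mathcal E(v,\tilde v)\le C_\chi\delta R^{-1/2}\le S_\delta\,\delta/9.$$
By (5.1), replacing $\mathcal E$ by $\|\cdot\|^2$ changes these quantities by at most $C_{\chi,R}\,\delta\varepsilon$. Hence, for small $\varepsilon$,
$$M:=\max(\|v\|^2,\|\tilde v\|^2)+(v,\tilde v)\le S(1+\delta/3).$$
The function $M^{1/(q-2)}(v+\tilde v)$ belongs to $\mathcal N$. Therefore $E_1\le2M^{1/\delta}\le2e^{1/3}E<3E$. ∎

## 6. Proof of Theorem 1.3

In this section $\varepsilon=2-\alpha\downarrow0$, and $F$ is either $f$ or $u^3+\gamma u^2$. In the second case we put $p=2$. Let $Q_\pm$ be the positive and negative even solitary waves of $-u''+u=F(u)$.

Fix $\theta<1$, arbitrarily close to $1$; constants may depend on $\theta$. In (3.1) we have $w\le C\varepsilon\min(\lambda^\alpha,\lambda^{-\alpha})$ outside $[\theta,1/\theta]$, while $\int_\theta^{1/\theta}w\to\frac12$. It follows that $G\to\frac12e^{-|x|}$ in $W^{1,1}$, that $xK\to\frac12xe^{-x}$ in $L^1(0,\infty)$, and that $K\le Cx^{-1/2}$ on $(0,1)$. It also follows that
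$$G*\psi\le C\psi,\qquad\text{where }\psi=e^{-\theta|x|}+\varepsilon\langle x\rangle^{-1-\alpha}.$$
Let $c_\alpha=\pi^{-1}\Gamma(2+\alpha)\sin\frac{\pi\alpha}2$, which is comparable to $\varepsilon$. Splitting (3.1) at $\theta$ and $1/\theta$ gives, for $x\ge1$,
$$ce^{-x/\theta}+(1-o(1))\,c_\alpha x^{-2-\alpha}\le K(x)\le Ce^{-\theta x}+(1+o(1))\,c_\alpha x^{-2-\alpha},\tag{6.1}$$
$$K(x-t)\le Ce^{t/\theta}K(x)\qquad(0\le t\le x-1).\tag{6.2}$$
In (6.1), $o(1)\to0$ as $x\to\infty$, uniformly in $\varepsilon$.

Consider a sequence of functions $u\in C_0(\mathbb R)$ with $\varepsilon\to0$ and
$$u=G*g,\qquad g=F(u)+\sum_jb_jZ(\cdot-x_j),\qquad\Big\|u-\sum_jQ_j(\cdot-x_j)\Big\|_\infty+\max_j|b_j|\to0.\tag{6.3}$$
Here $Z$ is as in Section 4, $Q_j\in\{Q_+,Q_-\}$, and $x_1<\dots<x_n$, where $n$ may vary. We assume that the gaps $d_k=x_{k+1}-x_k$ have minimum $d\to\infty$. Put
$$m_j=\int Q_j,\qquad\mathcal L_j(\lambda)=\int F(Q_j)\cosh\lambda x\,dx,\qquad\Theta_k=\sum_{j\le k}b_j\int u'Z(\cdot-x_j).$$
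For $0\le\lambda<1$ we have $\mathcal L_j(\lambda)=(1-\lambda^2)\int Q_j\cosh\lambda x$, and $\mathcal L_j(1)=2\lim_{x\to\infty}e^xQ_j(x)$. So $\mathcal L_j(0)=m_j$, and $\mathcal L_j$ has the strict sign of $Q_j$ on $[0,1]$.

**Lemma 6.1.** *We have $u\in H^{1+\alpha}$. If $d_k\le\frac32d$, then*
$$\Theta_k=T_k+c_\alpha\sum_{i\le k<j,\ j-i\ge2}\frac{m_im_j}{(x_j-x_i)^{2+\alpha}}+o(K(d_k)),$$
*where*

*(a) $T_k=(m_km_{k+1}+o(1))\,c_\alpha d_k^{-2-\alpha}+O(e^{-\theta d_k})$;*

*(b) along a subsequence, $T_k/K(d_k)\to\int\mathcal L_k\mathcal L_{k+1}\,d\nu$ for some probability measure $\nu$ on $[0,1]$.*

*Proof.* For any $\eta>0$ we eventually have $|g|\le\eta|u|+C_\eta\sum_j\psi(\cdot-x_j)$. Iterating $|u|\le G*|g|$ gives $|u|\le C\sum_j\psi(\cdot-x_j)$. Hence $u\in L^2$, and then $u\in H^{1+\alpha}$.

This bound allows us to write $g=\sum g_j+\tau$, where $g_j$ is supported on the points whose nearest centre is $x_j$, and
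$$|g_j|\le Ce^{-p\theta|x-x_j|},\qquad|\tau|\le C\varepsilon^p\sum_j\langle x-x_j\rangle^{-1-\alpha}.$$
Moreover $g_j(x_j+\cdot)-F(Q_j)\to0$, uniformly in $j$.

Apply (3.3) at the midpoint $z$ of the $k$-th gap. This gives
$$\Theta_k=\iint_{x<z<y}K(y-x)g(x)g(y)\,dx\,dy+O(|u(z)|^{p+1}).$$
By (6.1) and $p>1$, the error is $o(K(d_k))$ when $\theta$ is close to $1$.

Consider the terms containing $\tau$. On an interval of length $d$, the $L^1$ norms of $\tau$ and $g$ are $O(\varepsilon^p)$ and $O(1)$. So the region $y-x\ge d/4$ contributes $O(\varepsilon^pd^{-2-\alpha})$. In the remaining region $|\tau|\le C\varepsilon^pd^{-1-\alpha}$ and $|g|\le Cd^{-1-\alpha}$, while $\int_0^\infty xK=\frac12$. Hence all these terms are $o(K(d_k))$.

For $i\le k<j$ and $D=x_j-x_i$, the pair $g_i,g_j$ contributes $\int_{t>-D}h_{ij}(t)K(D+t)\,dt$. Here $|h_{ij}|\le C(1+|t|)e^{-p\theta|t|}$, and $h_{ij}-F(Q_i)*F(Q_j)\to0$ uniformly in $i,j$. By (6.1), the contribution equals
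$$(m_im_j+o(1))\,c_\alpha D^{-2-\alpha}+O(e^{-\theta D}).$$
Let $T_k$ be the contribution of the adjacent pair. There are at most $l$ pairs with $j-i=l$, and for these $D\ge ld$. Also $e^{-2\theta d}=o(K(d_k))$. This proves the expansion and (a).

Finally, $K(d_k+t)/K(d_k)$ is the Laplace transform of the probability measure $\lambda e^{-\lambda d_k}w(\lambda)\,d\lambda/K(d_k)$. By the lower bound in (6.1), valid for every $\theta<1$, these measures concentrate on $[0,1]$. Along a subsequence the quotient therefore converges to $\int e^{-\lambda t}d\nu$. If $p\theta^2>1$, the region $d_k+t<1$ is negligible, and (6.2) allows dominated convergence on the rest. This gives (b). ∎

*Proof of Theorem 1.3(i).* Let $u$ run through a sequence of solitary waves with $\alpha\to2$. Put $M=\|u\|_\infty$. Since $u=G*f(u)$, we have $M\ge1$. Let $\omega=M^{1-p}$.

For any points $x_0$, the functions $v=M^{-1}u(x_0+\omega^{1/\alpha}\,\cdot)$ solve $Pv=f(v)+(1-\omega)v$. A subsequence converges in $C^1_{\rm loc}$ to a solution of $-v''+\omega v=f(v)$, with the limiting value of $\omega$. Passing to the limit in (3.3) gives
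$$\tfrac12(v^2-v'^2)=\tfrac1q|v|^q+\tfrac{1-\omega}2v^2,\qquad\text{that is,}\qquad v'^2=\omega v^2-\tfrac2q|v|^q.$$
Choosing $x_0$ at a maximum of $|u|$ shows that $M\to Q_+(0)$. For general $x_0$, it shows that every limit of translates of $u$ is zero or a translate of $Q_\pm=\pm Q_+$.

In each component of $\{|u|>Q_+(0)/2\}$, choose a maximum point $x_j$ of $|u|$. By the description of the limits, (6.3) holds with $b=0$, and the gaps tend to infinity.

Suppose there are at least two centres, and choose $k$ with $d_k=d$. Since $f(Q_+)>0$, we have $|\mathcal L_j|\ge m_+:=\int Q_+$ on $[0,1]$. Lemma 6.1 and (6.1) then give
$$0=|\Theta_k|\ge m_+^2K(d)\Big(1-\sum_{l\ge2}l^{-3}-o(1)\Big)>0,$$
a contradiction. So there is only one centre. Up to sign and translation, $u\to Q_+$ uniformly and $u'(0)=0$.

Suppose two distinct solutions had these properties along a sequence. Their difference, normalized in $L^\infty$, solves $v=G*(Vv)$ with $V\to pQ_+^{p-1}$ uniformly. Its limit is a bounded solution of the linearized ODE, hence a multiple of $Q_+'$. Since $v'(0)=0$ and $Q_+''(0)\ne0$, the limit is zero. Then $Vv\to0$ uniformly, which contradicts $\|v\|_\infty=1$. As a ground state exists [FL], it is the only solitary wave. ∎

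*Proof of Theorem 1.3(ii).* Take $n=2N+1$ and $x_1=0$, with $Q_j=Q_-$ for odd $j$ and $Q_j=Q_+$ for even $j$. Let the gaps vary in $[L_-,L_+]$, where $L_\pm=(1\pm\eta)\log(1/\varepsilon)$ and $\eta>0$ is small and fixed.

Put $W=\sum Q_j(\cdot-x_j)$. We solve the first two relations of (6.3) for $u=W+\phi$, under the constraints $\int\phi\,Z(\cdot-x_j)=0$. We work in $C_0(\mathbb R)\times\mathbb R^n$ with the supremum norms. The error $\|W-G*F(W)\|_\infty$ tends to zero uniformly in $N$, and the linearization is Fredholm of index zero.

Its inverse is bounded uniformly in $N$. Indeed, take a normalized sequence whose images tend to zero. Near any sequence of centres, its limits are bounded solutions of
$$-\phi''+\phi-F'(Q_\pm)\phi=bZ,\qquad\int\phi Z=0.$$
Pairing with $Q_\pm'$ gives $b=0$, and then $\phi=0$. So $\max|b_j|\to0$ and $F'(W)\phi\to0$ uniformly. This forces $\|\phi\|_\infty\to0$, a contradiction.

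The contraction principle now yields (6.3), continuously in the gaps and uniformly in $N$. Lemma 6.1 allows $n$ to vary, so the following two sign conditions also hold uniformly in $N$.

If $d_k=L_-$, then $K(d_k)/\varepsilon\to\infty$ by (6.1). Neighbouring humps have opposite signs, so Lemma 6.1(b) gives $\Theta_k<0$.

If $d_k=L_+$, the exponential terms are negligible. Across each gap there is a pair of humps $Q_-$ with $j-i=2$, and only pairs with $j-i$ odd contribute negatively. By Lemma 6.1(a) and (2.1),
$$\frac{\Theta_k}{c_\alpha m_-^2L_-^{-2-\alpha}}\ge\frac1{16}\Big(\frac{1-\eta}{1+\eta}\Big)^4-\frac1{17}\sum_{l\text{ odd}}l^{-3}-o(1).$$
This is positive for small $\eta$, because $\sum_{l\text{ odd}}l^{-3}<1.052<17/16$.

By Miranda's theorem, there are gaps for which $\Theta_1=\dots=\Theta_{n-1}=0$. Also $\Theta_n=\int u'(Pu-F(u))=0$. Since $\int u'Z(\cdot-x_j)\to\int Q_j'Z\neq0$, all the $b_j$ vanish. Thus $u$ is a solitary wave with $2N+1$ humps, and the threshold for $\alpha$ does not depend on $N$. ∎
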